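\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb}

\newtheorem{defi}{\textbf{Definition}}[section]
\newtheorem{theo}[defi]{\textbf{Theorem}}
\newtheorem{lemma}[defi]{\textbf{Lemma}}
\newtheorem{prop}[defi]{\textbf{Proposition}}
\newtheorem{coro}[defi]{\textbf{Corollary}}

\newcommand{\MCG}{\mathcal{MCG}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}^2}

\title{An atoroidal surface bundle over a surface\\ with non-hyperbolic fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}{\bf Abstract. } We construct a closed surface subgroup of a mapping class group that is purely pseudo-Anosov but not convex cocompact. The associated surface bundle is a closed aspherical $4$-manifold whose fundamental group contains no Baumslag--Solitar group, and yet is not hyperbolic. It follows that Gromov's hyperbolization question has a negative answer for closed aspherical manifolds in every dimension at least $4$. The mapping classes are obtained by slitting a surface along long segments and folding the slits back in a different way.
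\end{center}

Let $S$ be a closed orientable surface of genus at least $2$, and let $\MCG(S)$ be its mapping class group.

\begin{defi}
A subgroup of $\MCG(S)$ is \emph{purely pseudo-Anosov} if each of its non-trivial elements is pseudo-Anosov. It is \emph{convex cocompact} if it is finitely generated and its orbit maps to the curve complex are quasi-isometric embeddings.
\end{defi}

Convex cocompactness was introduced by Farb and Mosher \cite{FM}; the equivalent definition above comes from \cite{KL1,H}. A torsion-free convex cocompact group is purely pseudo-Anosov, and Farb and Mosher asked about the converse.

The question matters most for the fundamental group of a closed surface $B$. An embedding of $\pi_1(B)$ in $\MCG(S)$ is the monodromy of an $S$-bundle $E\to B$, and $E$ is a closed aspherical $4$-manifold. The image is purely pseudo-Anosov exactly when $\pi_1(E)$ contains no Baumslag--Solitar group. It is convex cocompact exactly when $\pi_1(E)$ is hyperbolic \cite{FM,H}. Thus one is asking whether Thurston's hyperbolization theorem for bundles over the circle has a coarse analogue for bundles over surfaces. This is a case of Gromov's question: is a group with a finite classifying space and no Baumslag--Solitar subgroup hyperbolic?

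Bowditch \cite{Bo} proved that a closed surface group has only finitely many conjugacy classes of purely pseudo-Anosov copies in $\MCG(S)$. Dahmani and Fujiwara \cite{DF} extended this to all finitely presented one-ended groups. No such copy was known until Kent and Leininger \cite{KL2} constructed purely pseudo-Anosov surface groups. They expect their groups to be convex cocompact, and they leave open whether an extension of a surface group can be a counterexample to Gromov's question. We show that a surface bundle over a surface can be one.

\begin{theo}\label{theo;main}
There are closed orientable surfaces $S$ and $B$ of genus at least $2$, and an injective homomorphism $\rho:\pi_1(B)\to\MCG(S)$ with purely pseudo-Anosov image, such that infinitely many conjugacy classes of $\pi_1(B)$ are mapped into a single conjugacy class of $\MCG(S)$. In particular, the image of $\rho$ is not convex cocompact.
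\end{theo}

The last assertion holds because these classes have unbounded stable word length in $\pi_1(B)$, but all have the same translation length in the curve complex. For the bundle, we use the finiteness theorem of Gromov and Delzant on which \cite{DF} is modelled.

\begin{prop}\cite{De}\label{prop;delzant}
A hyperbolic group has only finitely many conjugacy classes of subgroups isomorphic to a given finitely presented one-ended group.
\end{prop}

\begin{coro}\label{coro;bundle}
There is a closed orientable aspherical $4$-manifold $E$, which is a surface bundle over a surface, such that $\pi_1(E)$ is not hyperbolic and contains no Baumslag--Solitar group (in particular, no $\Z^2$).
\end{coro}

{\it Proof. } Let $E$ be the bundle with monodromy $\rho$. By Thurston's theorem, the preimage in $\pi_1(E)$ of an infinite cyclic subgroup of $\pi_1(B)$ is the fundamental group of a closed hyperbolic $3$-manifold. A Baumslag--Solitar subgroup would have cyclic image in $\pi_1(B)$, so it would lie in one of these preimages. This is impossible.

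The classes given by Theorem \ref{theo;main} provide infinitely many preimages that are isomorphic to one another and pairwise non-conjugate in $\pi_1(E)$. By Proposition \ref{prop;delzant}, $\pi_1(E)$ is not hyperbolic. $\square$

\begin{coro}\label{coro;alldim}
For every $n\geq4$, there is a closed aspherical $n$-manifold whose fundamental group is not hyperbolic and contains no Baumslag--Solitar group.
\end{coro}

By geometrization there is no such manifold for $n\leq 3$. The first counterexample to Gromov's question is due to Italiano, Martelli and Migliorini \cite{IMM}. It is the fundamental group of a $4$-dimensional pseudo-manifold with singular points. We know of no earlier example that is a closed aspherical manifold.

Our method starts from the familiar action of a right-angled Artin group by powers of Dehn twists \cite{CP,K}, here along the sides of a pentagon drawn on a sphere. By \cite{KMT}, this action contains no purely pseudo-Anosov surface group. We therefore pass to a branched cover in which every twisting curve bounds a long thin disc, so that the twists acquire finite order. A congruence condition ensures that the curves still bound discs after any sequence of twists. We then show that all elements of infinite order are pseudo-Anosov. This is the content of Section \ref{sec;refolding}.

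In Section \ref{sec;surfaces} we find a distorted closed surface group in the resulting graph product of finite groups. The use of right-angled pentagons to produce distortion comes from Wise \cite{W} and from Barnard, Brady and Dani \cite{BBD}; see also \cite{BB} for distorted surface groups. We combine it with Davis's reflection trick \cite{Dav}, with a labelling of walls in the spirit of Haglund and Wise \cite{HW}, and with Agol's separability theorem \cite{A}. We make no attempt to estimate the genera of $S$ and $B$.

\section{Refolding a tiled surface}\label{sec;refolding}

Let $P$ be the regular right-angled hyperbolic pentagon. Its sides are given \emph{types} $i\in\Z/5$, in cyclic order. Two types are \emph{adjacent} if they differ by $\pm1$. A \emph{pentagon complex} is a union of copies of $P$, glued along sides and vertices so as to preserve types. A \emph{line of type $i$} is a connected component of the union of the edges of type $i$. Two distinct lines can meet only if their types are adjacent.

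The double $O$ of $P$ is a hyperbolic orbifold: a sphere with five cone points of angle $\pi$. Every orbifold cover of $O$ is a pentagon complex. Its vertices have valence $4$, except for the cone points. These have valence $2$, and we call them \emph{poles}. A pole is an end of exactly two lines, which have adjacent types.

\begin{defi}[Folded surfaces]
A \emph{folded surface} is a connected finite orbifold cover $F$ of $O$ in which no line is a circle. Thus every line is an embedded segment joining two distinct poles. The \emph{spacing} of $F$ is the least distance between two distinct points of $\HH$ lying above poles of $F$.
\end{defi}

Let $F$ be a folded surface whose number of poles is even and at least $4$. Choose a double cover $\hat F\to F$ branched at the poles, with involution $\iota$. An \emph{arc} of $F$ is a geodesic segment joining two poles, possibly equal, with no pole in its interior. Lift it to $\HH$, and let $a,a'$ be the half-turns about its ends. Then $aa'\in\pi_1(\hat F)$, and $\iota$ changes the sign of its class in $H_1(\hat F;\Z)$. We say that the arc is \emph{visible} if this class is non-zero.

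An arc with distinct ends is visible. Indeed, join one of its ends to a third pole by a path in general position. The preimages in $\hat F$ of the arc and of this path are closed curves with odd intersection number. In particular, all lines are visible.

\begin{lemma}[Dihedral covers]\label{lem;dihedral}
Let $\mathcal A$ be a finite family of visible arcs of $F$ containing all the lines. For every sufficiently large prime $p$, and for $n=p$ or $n=p^2$, there is an orbifold cover $F_n\to F$ with fibre $\Z/n$ such that:
\begin{itemize}
\item[(i)] the monodromy consists of maps $y\mapsto\pm y+c$; it is a reflection around each pole, and a translation by a unit around each line;
\item[(ii)] the preimage of each line is a single segment, and $F_n$ is a folded surface with as many poles as $F$;
\item[(iii)] no lift of an arc of $\mathcal A$ joins two poles of $F_n$.
\end{itemize}
\end{lemma}

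{\it Proof. } Choose $\xi:H_1(\hat F;\Z)\to\Z$ with $\xi\circ\iota=-\xi$ that is non-zero on the class of each arc of $\mathcal A$. Let $p$ be an odd prime dividing none of these values. Let $h\in\pi_1(\hat F)$ act on $\Z/n$ by $y\mapsto y+\xi(h)$, and let one chosen half-turn act by $y\mapsto-y$. This defines an action of the orbifold group of $F$.

Every half-turn acts as a reflection, with exactly one fixed point. So there is exactly one pole above each pole. For the half-turns $a,a'$ of an arc of $\mathcal A$, the product $aa'$ is a translation by a unit. Hence $a$ and $a'$ have different fixed points, and they generate a transitive group. This gives (i) and (iii). It also shows that the preimage of a line is connected. This preimage contains a pole, so it is a segment. $\square$

\begin{prop}\label{prop;sparse}
There are folded surfaces of arbitrarily large spacing whose number of poles is even and at least $4$.
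\end{prop}

{\it Proof. } The double cover of $O$ branched at two non-adjacent vertices is a folded sphere with six poles. Lemma \ref{lem;dihedral} gives a folded cover of it with six poles and genus $(p-1)/2>0$. The distances between vertices of the tiling of $\HH$ form a closed discrete set. So it suffices to show how to increase the spacing $d$ of a folded surface $F$ of positive genus, whose number of poles is even and at least $6$, by passing to a cover of the same kind.

The open balls of radius $d/2$ about the poles are disjoint embedded cones. An arc of length $d$ is a union of two distinct radii of such balls. Its lifts to the universal cover of the underlying surface of $F$, which is a plane, are therefore embedded segments or embedded loops. Each such loop bounds a disc. By residual finiteness there is a finite unbranched cover $F'$ of the underlying surface in which all these segments and discs embed, and in which each of the discs misses some pole. The surface $F'$ is again folded.

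We claim that every arc of length $d$ in $F'$ is visible. We only need to consider a loop based at a pole $x$. By Gauss--Bonnet, its disc has at least one pole in its interior. Push the loop off $x$ to a simple closed curve $b$, choosing the side so that $b$ encloses an even number of poles. This number is positive, and there is also a pole outside $b$. Hence $b$ has two lifts to $\hat F'$, and together they separate $\hat F'$ into two connected pieces. Each lift $\hat b$ is therefore non-separating, and $\iota[\hat b]=-[\hat b]$. Up to conjugacy, the half-turns of the loop are $a$ and $\hat b a\hat b^{-1}$. Their product has class $\iota[\hat b]-[\hat b]=-2[\hat b]\neq0$, which proves the claim.

Now apply Lemma \ref{lem;dihedral} to the lines of $F'$ and its arcs of length $d$. The resulting cover has spacing greater than $d$. $\square$

\medskip

Let $D$ be a large constant, to be fixed in \S\ref{sec;geodesics}. Fix a surface $F$ given by Proposition \ref{prop;sparse}, with spacing greater than $D$. For a large prime $q$, let $F_{q^2}$ be the cover given by Lemma \ref{lem;dihedral} for the family of lines.

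This cover is obtained by taking $q^2$ copies of each pentagon of $F$, indexed by $\Z/q^2$, and gluing them across each edge of $F$ by a map $y\mapsto\pm y+c$. The product of the gluing maps around a vertex of valence $4$ is trivial.

\begin{defi}[States]
A \emph{state} is a system of gluing maps $y\mapsto\pm y+c$ of $\Z/q^2$ that has trivial product around each vertex of valence $4$, and that is congruent modulo $q$ to the system defining $F_{q^2}$. We use the same word for the resulting cover of $F$. The vertices of a state that lie above poles of $F$ are called \emph{special}.
\end{defi}

There are finitely many states. Property (i) of Lemma \ref{lem;dihedral} can be read modulo $q$, so it holds for all states. Hence so does property (ii): every state is a folded surface.

Let $S$ be a state, and slit it along all its lines of type $i$. A line of length $\ell$ gives an oriented boundary circle $\mathbb R/2\ell\Z$, and one recovers $S$ by folding this circle by $t\sim-t$. The \emph{move} $\tau_i$ folds each of these circles by $t\sim 2\ell/q-t$ instead. In other words, it displaces the two fold points by $\ell/q$ along the circle.

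\begin{lemma}\label{lem;moves}
The moves send states to states. They define an action, on the set of states, of the graph product
$$G_q=\langle\,\tau_i,\ i\in\Z/5\ \mid\ \tau_i^q=1,\ [\tau_i,\tau_{i+2}]=1\,\rangle .$$
\end{lemma}

{\it Proof. } A line of length $\ell$ covers a line of $F$ of length $\ell_0=\ell/q^2$. The new folding differs from the old one by the rotation of length $2q\ell_0$, which covers the identity of the corresponding slit of $F$. So the new surface is still a cover of $F$, unbranched above the vertices of valence $4$. This rotation is the $q$-th power of the monodromy around the line. Hence each gluing map changes by a translation by a multiple of $q$, and we obtain a state.

After $q$ moves the two fold points have been exchanged, so the folding is the original one. Finally, lines of types $i$ and $i+2$ are disjoint, so the corresponding moves commute. $\square$

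\medskip

Thin neighbourhoods of the lines of type $i$ are disjoint discs, both in $S$ and in $\tau_iS$. The identity map of their complement extends to a homeomorphism $S\to\tau_iS$, which is unique up to isotopy by the Alexander trick. Here and below, a state is regarded as a closed surface, and \emph{the poles are not marked}. By the same uniqueness, these homeomorphisms satisfy the relations of $G_q$ up to isotopy. The stabilizer $G_S$ of a state $S$ has finite index in $G_q$, and we obtain a homomorphism $G_S\to\MCG(S)$.

\begin{theo}\label{theo;pA}
If $D$ is large enough, then for every sufficiently large prime $q$ and every state $S$, all elements of infinite order of $G_S$ have pseudo-Anosov image in $\MCG(S)$.
\end{theo}

\subsection{Geodesics and lines}\label{sec;geodesics}

Let $\tilde S$ be the universal cover of the underlying surface of a state $S$, with its pentagons, lines, poles and piecewise hyperbolic metric. Its lines are compact segments. Its special vertices, which include the poles, are more than $D$ apart. The distance from a point to the set of special vertices can be read in $F$, so moves do not change it.

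In what follows, uniform constants and the constants implied by $O(\cdot)$ do not depend on $D$, $q$ or $S$, provided that $D$ is large.

\begin{lemma}\label{lem;geometry}
The surface $S$ has genus at least $2$, and $\tilde S$ is uniformly bi-Lipschitz to a Riemannian plane of uniformly pinched negative curvature, equivariantly. Each ball of radius $D/10$ is modelled, with its tiling, on a ball of $\HH$ or of the quotient of $\HH$ by the half-turn about a vertex. Lines are uniform quasi-geodesics, and the nearest point projection of a line to another line has diameter $O(1)$.
\end{lemma}

{\it Proof. } We use the two-dimensional version of the $2\pi$ theorem of Gromov and Thurston. Up to distance $D/2$ from a pole, the metric is $dr^2+(\frac12\sinh r)^2d\theta^2$, with $\theta\in\mathbb R/2\pi\Z$. On a fixed interval $[0,r_0]$, replace $\frac12\sinh r$ by a strictly convex function that is equal to $\sinh r$ near $0$. This gives a smooth metric of negative curvature on $S$.

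A ball of radius $D/10$ in $\tilde S$ that meets a modified region lies in the standard cone about the pole. If it meets no such region, it is a ball of $\HH$ by the Cartan--Hadamard theorem. In the two models, lines are uniform quasi-geodesics, and distinct lines diverge uniformly. The last assertions now follow from the local-to-global principle for quasi-geodesics. $\square$

\medskip

We choose a constant $L$ much larger than all uniform constants, then $R$ much larger than $L$, and we take $D=R^3$.

An \emph{axis} is the axis in $\tilde S$ of a non-trivial element of $\pi_1(S)$, for the smooth metric. It is a uniform quasi-geodesic, and it separates $\tilde S$ into two sides.

\begin{defi}[Following and crossing]
Let $\alpha$ be an axis and $\sigma$ a line. Let $I_\sigma(\alpha)$ be the smallest subsegment of $\sigma$ that contains the nearest point projection of $\alpha$. We say that $\alpha$ \emph{follows} $\sigma$ if $I_\sigma(\alpha)$ has length at least $L$. We say that $\alpha$ \emph{crosses $\sigma$ deeply} if it does not follow $\sigma$, and the two ends of $\sigma$ lie on opposite sides of $\alpha$, at distance at least $R$ from it.
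\end{defi}

By hyperbolicity, if $\alpha$ follows $\sigma$, then $I_\sigma(\alpha)$ lies within $O(1)$ of $\alpha$. If it does not, then the part of $\sigma$ within $O(1)$ of $\alpha$ has diameter $O(L)$, and $\sigma$ moves away from $\alpha$ at a linear rate.

Consider a \emph{letter of type $i$}, that is, a power $\tau_i^j\neq1$, taking $S$ to $S'$. Lift it to a homeomorphism $\tilde S\to\tilde S'$. It matches the pentagons of the two covers, their lines of types $i$ and $i\pm2$, and their axes. Let $\alpha$ and $\alpha'$ be corresponding axes. We compare them as follows.

The dual graph of the tiling, whose vertices are the pentagons, is uniformly quasi-isometric to $\tilde S$. The \emph{carrier} of a line is the set of pentagons that have a side on it. Cone off the carriers of the lines of type $i$, by joining any two pentagons of the same carrier by an edge. \emph{The resulting graph is the same for $\tilde S$ and for $\tilde S'$.} Since carriers are finite and there are finitely many orbits of them, this graph contains a geodesic $\hat\beta$ joining the two ideal points of $\alpha$. Replace each new edge of $\hat\beta$ by a shortest path in its carrier. We obtain a path $\beta$ in $\tilde S$ and a path $\beta'$ in $\tilde S'$.

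We use a standard fact from the theory of relative hyperbolicity; see \cite[Section 1]{Si}. Suppose that, in a hyperbolic graph, one cones off a family of uniformly quasiconvex subsets with uniformly bounded projections on one another. Then the path obtained in this way from a geodesic of the coned-off graph is a uniform quasi-geodesic. Moreover, if the geodesic goes through one of the subsets, then the part of the path before the entry point, and the part after the exit point, have uniformly bounded projections on that subset.

By Lemma \ref{lem;geometry}, this applies here. In particular, $\beta$ and $\beta'$ are at Hausdorff distance $O(1)$ from $\alpha$ and $\alpha'$ respectively.

\begin{lemma}[Effect of a letter of type $i$]\label{lem;transport}\mbox{}
\begin{itemize}
\item[(i)] If $\alpha$ follows a line $\sigma$ of type $i\pm2$, then $I_\sigma(\alpha')$ contains $I_\sigma(\alpha)$, up to $O(1)$ at each end.
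\item[(ii)] If $\alpha$ crosses deeply a line $\lambda$ of type $i$, at a point $u$, then $I_\lambda(\alpha')$ has length at least $R$. Its ends are within $O(1)$ of two pentagons which, in $\tilde S$, are within $O(L)$ of $u$.
\item[(iii)] Suppose that $\alpha$ follows a line $\sigma$ of type $i\pm1$, and let $J\subset I_\sigma(\alpha)$ have length $L$. Then $\alpha$ crosses deeply at least two lines of type $i$ that meet the middle third of $J$. Distinct lines $\sigma$ give rise to distinct lines of type $i$.
\end{itemize}
\end{lemma}

{\it Proof. } For (i), take a pentagon of the carrier of $\sigma$ at an end of $I_\sigma(\alpha)$. In the coned-off graph, it is at distance $O(1)$ from $\hat\beta$. In $\tilde S'$ it is therefore joined to $\beta'$ by a bounded number of dual edges and of paths in carriers of type $i$. Each of these has projection of diameter $O(1)$ on $\sigma$. So the projection of $\alpha'$ comes within $O(1)$ of both ends of $I_\sigma(\alpha)$.

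For (ii), the path $\beta$ is properly homotopic to $\alpha$ in the complement of the ends of $\lambda$. So it crosses $\lambda$ an odd number of times. The geodesic $\hat\beta$ goes only once through the carrier of $\lambda$. Hence it enters and leaves this carrier on opposite sides of $\lambda$, within $O(L)$ of $u$. On the circle $\mathbb R/2\ell\Z$ of the slit, the entry and exit are at $t+O(L)$ and $-t+O(L)$, where $R\leq t\leq\ell-R$. The new fold points are $s$ and $s+\ell$, where $D\leq s\leq\ell-D$. After the new folding, the distance along the line between the images of $t$ and $-t$ is
$$2\min\{t,\ \ell-t,\ s,\ \ell-s\}\ \geq\ 2R .$$
Up to $O(1)$, the segment $I_\lambda(\alpha')$ runs from the entry to the exit. This proves (ii).

For (iii), a line $\lambda$ of type $i$ crosses $J$ at every second vertex. Suppose that it does so in the middle third. On both sides of this vertex $\alpha$ stays close to $J$, while $\lambda$ diverges from $J$. Hence $I_\lambda(\alpha)$ has length $O(1)$, and the two halves of $\lambda$ leave $\alpha$ on opposite sides. So $\alpha$ crosses $\lambda$ deeply, unless $\lambda$ has an end within $O(R)$ of $J$. There is at most one pole within $O(R)$ of $J$, and it is an end of at most one line of type $i$. This gives the two lines.

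If the same $\lambda$ arose from $J\subset\sigma$ and from $J'\subset\sigma'$, the two crossing points would be $O(1)$ apart. Then $J$ and $J'$ would stay close over a length comparable to $L$, which forces $\sigma=\sigma'$. $\square$

\begin{lemma}\label{lem;strip}
Call the lines of types $i$ and $i+1$ \emph{outer}, and set $k=i+3$. Let $\alpha$ be an axis that follows no outer line and crosses no outer line deeply.
\begin{itemize}
\item[(i)] An arc of $\alpha$ that stays at distance at least $R^2$ from the poles lies within $O(1)$ of a single line of type $k$.
\item[(ii)] There are an end $x$ of an outer line, and two distinct lines $\kappa,\kappa'$ of type $k$, such that $I_\kappa(\alpha)$ and $I_{\kappa'}(\alpha)$ have length at least $R^2$ and come within $O(R^2)$ of $x$.
\end{itemize}
\end{lemma}

{\it Proof. } Consider a component of the complement of the outer lines in $\HH$. It is the orbit of a pentagon under the reflections in its sides of types $k-1,k,k+1$. So it is the strip formed by the carrier of a line of type $k$.

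For (i), take a subarc of length $R$, extend it by $R$ on both sides, and straighten it in the local model $\HH$. Suppose that the middle third of the resulting geodesic crosses an outer line. This line is not followed by $\alpha$, and it has no end nearby, so $\alpha$ would cross it deeply. Hence the middle third lies in one strip. Overlapping subarcs give the same line of type $k$, because distinct lines diverge.

For (ii), remove from $\alpha$, for each pole, the smallest arc containing the points within $R^2$ of that pole. The removed arcs have length $O(R^2)$, and the remaining ones have length at least comparable to $D$. By (i), each remaining arc follows a line of type $k$. Lines are compact, so two consecutive remaining arcs follow distinct lines $\kappa$ and $\kappa'$. Let $x$ be the pole between them.

Suppose that $x$ is not an end of an outer line. Then it is an end of a line of type $k$. Slit the local model at $x$ along this line. We obtain a half-plane of $\HH$, and no outer line meets its boundary. In this half-plane, $\kappa$ and $\kappa'$ lie in different strips. So they are separated by an outer line passing within $O(R^2)$ of $x$. This line still separates them once the slit is closed, and its ends are far away. Then $\alpha$ crosses it deeply, a contradiction. $\square$

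\subsection{Proof of Theorem \ref{theo;pA}}

Let $g\in G_S$ have infinite order, and suppose that its image is not pseudo-Anosov. By the Nielsen--Thurston classification, after replacing $g$ by a power, it fixes the conjugacy class of a non-trivial element $z\in\pi_1(S)$.

Conjugating in $G_q$, and changing $S$ accordingly, we may assume that $g$ is a cyclically reduced word in the letters. Consider its set of types, as a subgraph of the $5$-cycle of types. Letters from different components commute. Passing to $g^q$ removes the components that are single vertices, and there is at most one other component. So we may assume that the set of types of $g$ is connected and has at least two elements. In any power of $g$, two letters of the same type are then separated by a letter of an adjacent type.

We sort the letters of a large power $g^M$ into levels. A \emph{chain} is a subsequence of letters in which consecutive types are equal or adjacent. The \emph{level} of a letter is the maximal length of a chain ending at it. The letters of one level have distinct, non-adjacent types. So there are at most two of them, and they commute. Performing the levels one after the other amounts to performing $g^M$.

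A longest chain has one letter in each level. Let $t_n$ be the type of its letter of level $n$. By maximality, $t_{n+1}=t_n\pm1$. Let $S_n$ be the state reached after level $n$, and let $\alpha_n\subset\tilde S_n$ be the axis of $z$.

Since the set of types is connected, the letters of the first $n$ levels make up a power of $g$ followed by a word of bounded length. Hence there are only finitely many possibilities for the state $S_n$ together with the closed geodesic $\alpha_n/\langle z\rangle$. This finite list depends on $g$ and $z$, but not on $n$ or $M$.

\medskip

{\it Claim: } There is a number $N$, independent of $M$, with the following property. Let $n$ be at distance more than $N$ from the first and last levels, and write $\{t_n,t_{n+1}\}=\{i,i+1\}$. Then $\alpha_n$ follows only lines of type $k_n=i+3$, and it crosses no line of type $i$ or $i+1$ deeply.

\medskip

Suppose that $\alpha_n$ follows a line whose type is adjacent to $t_{n+1}$. In level $n+1$, perform the letter of type $t_{n+1}$ first, and then the other letter if there is one. By Lemma \ref{lem;transport} (iii), (ii) and (i), the axis $\alpha_{n+1}$ follows two lines of type $t_{n+1}$. This type is adjacent to $t_{n+2}$, so we can iterate. After $m$ levels, $\alpha_{n+m}$ follows $2^m$ distinct lines.

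To locate these lines, parametrize each axis so that $z$ acts as the translation by $1$. Give to a pentagon the coordinate of its projection on the axis. From one level to the next, the change in this coordinate is a $z$-invariant function of the pentagon. On the pentagons within a given distance of the axis, this function has bounded oscillation, because our list of possibilities is finite. Moreover, lines have bounded length, and each new line met the line that produced it. So all the $2^m$ lines pass close to an arc of $\alpha_{n+m}$ whose length is at most linear in $m$. Only linearly many lines can do so. The constants here depend on $g$, $z$, $F$ and $q$, but not on $n$ or $M$. We get a contradiction for some fixed $m$.

The same argument, run backwards, excludes the types adjacent to $t_n$. The only remaining type is $k_n$. Finally, suppose that $\alpha_n$ crosses deeply a line of type $t_{n+1}$. By Lemma \ref{lem;transport} (ii) and (i), $\alpha_{n+1}$ follows this line, which we have just excluded. The case of type $t_n$ is symmetric. This proves the claim.

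\medskip

From now on, we only use indices in the range of the claim. Lemma \ref{lem;strip} applies to each $\alpha_n$. The axis $\alpha_n$ contains a point at distance at least $D/2$ from all special vertices. By Lemma \ref{lem;strip} (i), it follows a line of type $k_n$ near this point, over a length at least $R$. There are two cases.

\medskip

{\it Case 1: for some $n$, we have $t_{n-1}\neq t_{n+1}$. } The argument is symmetric under reversing the order of the levels, and under reversing the cyclic order of the types. So we may assume that $(t_{n-1},t_n,t_{n+1})=(i-1,i,i+1)$. Then $k_{n-1}=i+2$ and $k_n=i+3$. The second letter of level $n$, if there is one, has type $i+2$ or $i+3$. Using both symmetries at once, we may assume that it does not have type $i+2$.

Far from the special vertices, $\alpha_{n-1}$ follows a line of type $i+2$ over a length at least $R$. By Lemma \ref{lem;transport} (i), the axis still follows this line after the letter of type $i$. By the claim, $\alpha_n$ follows no line of type $i+2$. So level $n$ has a second letter, of type $i+3$.

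Apply Lemma \ref{lem;transport} (iii) and (ii) to this letter. We obtain a line $\lambda$ of type $i+3$ such that $I_\lambda(\alpha_n)$ has length at least $R$, and has an end at distance at least $D/3$ from the special vertices. By Lemma \ref{lem;strip} (i), $\alpha_n$ stays close to a single line over a length $R^2$ on both sides of this end. That line must be $\lambda$, because distinct lines diverge. So $I_\lambda(\alpha_n)$ extends beyond its own end, which is absurd.

\medskip

{\it Case 2: the types $t_n$ alternate between $i$ and $i+1$. } Then $k_n=k=i+3$ for all $n$. Suppose that some level $n$ contains a letter of type $k\pm1$, and perform this letter first. Since $\alpha_{n-1}$ follows a line of type $k$, Lemma \ref{lem;transport} shows that $\alpha_n$ follows a line of type $k\pm1$. This contradicts the claim.

For $M$ large, the levels in our range contain a whole copy of $g$. So $g$ has no letter of type $k\pm1$. By connectedness, its set of types is $\{i,i+1\}$. Every level is then a single letter.

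Fix $n$, and take $x,\kappa,\kappa'$ as in Lemma \ref{lem;strip} (ii) for $\alpha=\alpha_n$. Let $\lambda$ be an outer line ending at $x$. One of the two letters leading from $S_n$ to $S_{n+1}$ and to $S_{n-1}$ has the type of $\lambda$. We apply it, and use the notation $\alpha'$, $\hat\beta$, $\beta$ of \S\ref{sec;geodesics}.

The path $\beta$ has a subpath of length $O(R^2)$, lying within $O(R^2)$ of $x$, that goes from near $I_\kappa(\alpha)$ to near $I_{\kappa'}(\alpha)$. Let $\lambda'\neq\lambda$ be a line of the same type as $\lambda$ that passes within $O(R^2)$ of $x$. Its ends are far from $x$, and $\alpha$ neither follows it nor crosses it deeply. So, in the local model at $x$, it does not separate $\kappa$ from $\kappa'$. The same holds for every outer line that does not end at $x$.

Slit the local model along the outer lines that end at $x$. It becomes a half-plane of $\HH$, or a pair of quadrants. In such a convex region, two distinct lines of type $k$ are separated by an outer line that is not on the boundary. Thus $\kappa$ and $\kappa'$ are separated in the model only by lines ending at $x$, and the subpath can be chosen to pass through the carrier of one of these lines. We take that line for $\lambda$. It follows that $I_\kappa(\alpha)$ and $I_{\kappa'}(\alpha)$ can be joined to $\lambda$ by paths of length $O(R^2)$ that cross no line of its type. Following $\lambda$, they are then within $O(R^2)$ of $x$ in the surface slit along all lines of this type.

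These distances do not increase when the slits are folded again. By Lemma \ref{lem;transport} (i), $\alpha'$ therefore follows both $\kappa$ and $\kappa'$ within $O(R^2)$ of $x$. But in the new state, $x$ is a special vertex that is no longer a fold point. So there is no pole within distance $D$ of $x$. By Lemma \ref{lem;strip} (i), $\kappa=\kappa'$. This contradiction completes the proof. $\square$

\section{Distorted surfaces in pentagon complexes}\label{sec;surfaces}

The link of a vertex in a pentagon complex is a bipartite graph with edges of length $\pi/2$. We say that the complex is \emph{negatively curved} if no link has a double edge. Equivalently, no two corners of pentagons are bounded by the same pair of edge germs. The complex is then locally CAT$(-1)$.

\begin{prop}\label{prop;embed}
Let $X$ be a finite connected negatively curved pentagon complex. Then $\pi_1(X)$ has a subgroup of finite index that embeds in $G_q$ for every sufficiently large $q$.
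\end{prop}

{\it Proof. } In the universal cover $\tilde X$, two edges of the same type make an angle at least $\pi$. So lines are convex trees. A \emph{wall} of a line is a component of the boundary of its $\epsilon$-neighbourhood, for a small $\epsilon$. Since links have no double edge, the projection of a wall to its line is locally injective, hence injective. We call its image the \emph{shadow} of the wall. The stabilizer of a wall acts cocompactly on the shadow, so it is quasiconvex.

Cutting each pentagon into five squares turns $X$ into a non-positively curved square complex. By \cite{A,HW}, quasiconvex subgroups of a cocompactly cubulated hyperbolic group are separable. Up to $\pi_1(X)$, there are finitely many pairs of walls of a common line whose shadows are less than three edges apart. So there is a normal subgroup $K$ of finite index such that the two walls of such a pair, when distinct, lie in different $K$-orbits.

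For $q$ large, label the $K$-orbits of walls by distinct elements $j(w)\in\Z/q$. Consider a path transverse to the walls. When it enters the neighbourhood of a line of type $i$ through a wall $w$, record $\tau_{2i}^{-j(w)}$. When it leaves through $w$, record $\tau_{2i}^{j(w)}$. Walls cross only when their types are adjacent, and $\tau_{2i}$ commutes with $\tau_{2i\pm2}$. So this defines a homomorphism $\psi:K\to G_q$.

Let $1\neq h\in K$. Let $c$ be the geodesic from the centre of a pentagon to its image under $h$. We may take $\epsilon$ so small that $c$ enters only the neighbourhoods of the lines it meets. By convexity, it enters each of them once, through a wall $w$, and leaves through a wall $w'$. In between, it crosses only walls of adjacent types. Thus $\psi(h)$ is a product of syllables $\tau_{2i}^{j(w')-j(w)}$, one for each line met by $c$, in the order of entry.

We always have $w\neq w'$. Indeed, suppose that $w=w'$. Then the intersection of $c$ with the line lies in the shadow of $w$. Where $c$ reaches the line, it makes an angle less than $\pi$ inside the band between $w$ and its shadow, which is impossible.

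Hence a syllable can be trivial only if $c$ runs along its line for at least three edges. If this line has type $i$, then $c$ crosses on the way lines of both types $i-1$ and $i+1$, each at a single point. Their syllables are non-trivial.

Now delete the trivial syllables. By the last paragraph, the word is not empty. Consider two remaining syllables that come from lines of the same type $i$. The union of the pentagons along the first line contains no other edge of type $i$, and its frontier lies in lines of types $i\pm2$. So, between the two lines, $c$ meets a line of type $i\pm2$. If the syllable of that line was deleted, then $c$ crosses along it a line of type $i\pm3=i\mp2$, whose syllable remains. In both cases our two syllables are separated by a non-trivial power of $\tau_{2i-1}$ or $\tau_{2i+1}$. So the word is reduced. By the normal form theorem for graph products \cite{Gr}, $\psi(h)\neq1$. $\square$

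\begin{lemma}\label{lem;torus}
There are a finite negatively curved pentagon complex $X_0$, a connected $\pi_1$-injective graph $\Gamma$ in its $1$-skeleton, and immersed loops $\gamma_m$ in $\Gamma$ that are all freely homotopic in $X_0$ and whose lengths tend to infinity.
\end{lemma}

{\it Proof. } The graph $\Gamma$ has five vertices $v_i$, for $i\in\Z/5$. For each $i$ and each $n\in\Z/100$, it has an edge $e_{i,n}$ of type $i$ from $v_{i-1}$ to $v_i$. Define $\varphi:\Gamma\to\Gamma$ by $\varphi(v_i)=v_{i+1}$, and by sending $e_{i,n}$ to the path of eight edges from $v_i$ to $v_{i+1}$ whose successive types are
$$i,\quad i+4,\quad i+3,\quad i+2,\quad i+2,\quad i+3,\quad i+3,\quad i+2,$$
and whose $r$-th edge has second index $n+r^2$. These paths are reduced. At $v_i$, the map $\varphi$ sends the germs of type $i+1$ injectively to germs of type $i+1$, and the germs of type $i$ injectively to germs of type $i+2$. So $\varphi$ is an immersion.

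Let $X_0$ be the mapping torus of $\varphi$. Its fundamental group is an ascending HNN extension of $\pi_1(\Gamma)$. We take $\gamma_m=\varphi^m(\gamma)$, for any immersed loop $\gamma$. It remains to tile $X_0$.

Give the type $i+1$ to the new edge $s_i$ that joins $v_i$ to $\varphi(v_i)$. The $2$-cell of $e=e_{i,n}$ has boundary $e\,s_i\,\varphi(e)^{-1}s_{i-1}^{-1}$. We tile it by three pentagons $P_0,P_1,P_2$. Here $P_0$ and $P_1$ share their side of type $i+4$, and $P_1$ and $P_2$ share their side of type $i+1$. The other sides are as follows:
\begin{itemize}
\item those of $P_2$ are the edges number $1,2,3,4$ of $\varphi(e)$;
\item those of $P_1$ are $s_{i-1}$ and the edges number $5,6$;
\item those of $P_0$ are $e$, $s_i$ and the edges number $7,8$.
\end{itemize}

We check that no corner is repeated. A corner between two edges of $\Gamma$ lies between the edges number $r$ and $r+1$ of some $\varphi(e_{i,n})$. Their second indices differ by $2r+1$. This determines $r$ and the order of the two edges, and then $i$ and $n$.

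The corners between $s_i$ and an edge of $\Gamma$ involve the edges $e_{i,n}$ at one end of $s_i$, and the edges $e_{i+2,n+64}$ at the other end. Each occurs once.

Every other corner involves an edge that is interior to a $2$-cell. Such an edge has two corners at each of its ends, and their other sides are distinct. $\square$

\begin{prop}\label{prop;surface}
There are a finite connected negatively curved pentagon complex $X$, a closed hyperbolic surface $\Sigma$, and a $\pi_1$-injective map $\Sigma\to X$, such that infinitely many closed geodesics of $\Sigma$ have freely homotopic images in $X$.
\end{prop}

{\it Proof. } Thicken $\Gamma$ to a compact surface $\Sigma_0$ with boundary. Each boundary component of $\Sigma_0$ projects to an immersed loop in $\Gamma$. Along each of these loops we attach to $X_0$ an annulus tiled by new pentagons, as follows.

Attach one pentagon along each edge of the loop. If two consecutive edges have the same type, glue their pentagons along the sides that issue from the common vertex. If they have different types, insert one more pentagon between these two sides. Every new corner involves a new edge, and no corner is repeated because the loop is immersed. Call the resulting complex $X_1$. The edges on the unattached boundary circles of the annuli are called \emph{free}. At each vertex of these circles, the angle is $\pi/2$ or $\pi$.

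Take copies of $X_1$ indexed by $(\Z/2)^{\Z/5}$. Glue each free edge of type $i$ in a copy to the same edge in the copy whose index differs only in the $i$-th coordinate. Every vertex of a free edge now has a cycle of length $4$ as its link. So the resulting complex is negatively curved. Let $X$ be one of its components.

The annuli in $X$ form a compact surface $Q$, possibly disconnected. Each component of $Q$ has several boundary circles, so these circles are essential. The complex $X$ is a graph of spaces, in which copies of $X_0$ are glued to the components of $Q$ along these circles.

Replace each copy of $X_0$ by a copy of $\Sigma_0$. We obtain a closed connected surface $\Sigma$ of negative Euler characteristic, with a map to $X$. The induced morphism of graphs of groups is an isomorphism on the underlying graphs and on the edge groups, and it is injective on the vertex groups. So it sends reduced words to reduced words, and $\pi_1(\Sigma)\to\pi_1(X)$ is injective.

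Finally, a copy of $\Sigma_0$ is an essential subsurface of $\Sigma$. So the loops $\gamma_m$ of Lemma \ref{lem;torus} have geodesic representatives in $\Sigma$ whose lengths tend to infinity. $\square$

\medskip

{\it Proof of Theorem \ref{theo;main}. } Take $\Sigma\to X$ from Proposition \ref{prop;surface}, and fix $D$ and $F$ as in Section \ref{sec;refolding}. Choose a prime $q$ large enough for both Theorem \ref{theo;pA} and Proposition \ref{prop;embed}, and let $S$ be a state. Since $G_S$ has finite index in $G_q$, some normal subgroup $K_0$ of finite index in $\pi_1(X)$ embeds in $G_S$. The group $K_0$ is torsion-free. By Theorem \ref{theo;pA}, the resulting homomorphism $\rho:K_0\to\MCG(S)$ sends every non-trivial element to a pseudo-Anosov class. In particular, it is injective.

Let $B$ be an orientable finite regular cover of $\Sigma$ with $\pi_1(B)\subset K_0$, and let $r$ be its degree. Let $x_m\in\pi_1(\Sigma)$ represent the geodesics of Proposition \ref{prop;surface}. The elements $x_m^r$ lie in $\pi_1(B)$. Their lengths tend to infinity, so they represent infinitely many conjugacy classes of $\pi_1(B)$.

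These elements are all conjugate in $\pi_1(X)$, so they fall into finitely many conjugacy classes of $K_0$. Infinitely many of them are therefore conjugate in $K_0$, and their images under $\rho$ are conjugate in $\MCG(S)$. $\square$

\medskip

{\it Proof of Corollary \ref{coro;alldim}. } We construct PL examples by induction, starting with Corollary \ref{coro;bundle}. Let $M$ be an example of dimension $n$. The relative strict hyperbolization of $M\times[0,1]$ is a compact aspherical manifold with $\pi_1$-injective boundary $M\sqcup M$, and its fundamental group is hyperbolic relative to the two boundary subgroups \cite{DJW,Be}. Its double $M'$ is a closed aspherical $(n+1)$-manifold. By Dahmani's combination theorem \cite{Da}, $\pi_1(M')$ is hyperbolic relative to two copies of $\pi_1(M)$.

These copies are undistorted and not hyperbolic, so $\pi_1(M')$ is not hyperbolic. Every Baumslag--Solitar group contains a solvable one. A solvable Baumslag--Solitar subgroup of $\pi_1(M')$ would be parabolic, so it would embed in $\pi_1(M)$. Hence there is none. $\square$

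\end{document}
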